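\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumptions}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Submodular Function Minimization with Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A submodular function on $n$ elements can be minimized in polynomial time from exact values. We ask how accurately this can be done when every value carries an arbitrary error of size at most $\epsilon$. Known methods come within $O(n\epsilon)$ of the minimum, while the known lower bound is about $\sqrt n\,\epsilon$. We show that, up to logarithmic factors, the answer is $n^{2/3}\epsilon$. The upper bound is attained by a randomized polynomial-time method that computes subgradients of the Lov\'asz extension over lengthened differencing intervals, an idea used in \cite{XBN} to stabilize BFGS updates. The lower bound holds for every randomized method that makes polynomially many evaluations.
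\end{abstract}

\section{Introduction}
Submodular function minimization is one of the basic tractable problems of combinatorial optimization \cite{GLS,Lovasz}. Its classical theory assumes exact function values. In many applications the objective is an entropy, an influence or the output of a simulation, and is known only approximately. In others it is known exactly but is only close to a submodular function. In both cases one wants to know by what factor an efficient method must amplify an error of size $\epsilon$ in the data.

We determine this factor up to logarithms. For a function on $n$ elements with values in $[-M,M]$, we give a randomized method that runs in time polynomial in $n$ and $\log(M/\epsilon)$ and has optimality gap
\[
O\big(\epsilon\,(n\ell)^{2/3}\big),\qquad\text{where } \ell=O\big(\log n+\log\log(nM/\epsilon)\big).
\]
Conversely, every method that makes polynomially many evaluations has gap
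\[
\Omega\big(\epsilon\,(n/\log n)^{2/3}\big)
\]
on some instance with $M=n^2\epsilon$.

Our starting point is the treatment of errors in the BFGS method by Xie, Byrd and Nocedal \cite{XBN}. They lengthen the interval over which differences are taken until the curvature seen across it exceeds the error. The error can then be absorbed into the curvature bounds, and the rest of the method needs no change. The usual subgradients in submodular minimization are differences over the shortest possible interval, a single element, so they invite the same remedy. The obstacle is that the rule in \cite{XBN} depends on a strong convexity constant, whereas the Lov\'asz extension is flat in some directions and has sharp kinks in others. We therefore learn a separate length for each direction.

The literature on minimization with errors includes the work of Blais et al.~\cite{Blais}, who run a cutting plane method with an approximate oracle in order to test juntas. El Halabi and Jegelka \cite{EJ} show that the projected subgradient method attains accuracy $O(n\epsilon)$. Modular functions can be learned to accuracy $O(\sqrt n\,\epsilon)$, and polynomially many evaluations cannot do better than order $\epsilon\sqrt{n/\log n}$ \cite{CDDK,FFT}. A modular function with hidden random signs gives the same lower bound for minimization. To our knowledge, these were the best upper and lower bounds for our problem.

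For general convex functions in dimension $n$, the amplification factor at high accuracy is $n$, up to logarithms \cite{BLNR,RL}. An improvement must therefore use more than the convexity of the Lov\'asz extension. Submodular maximization with errors is studied in \cite{HaS,HoS}, and minimization with independent zero-mean noise, which can be averaged away, in \cite{Ito}.

Several of our tools come from elsewhere. Gaussian differencing is standard \cite{NS}. Adapting its covariance to a smoothed Hessian is used in bandit convex optimization \cite{LG}, including for Lov\'asz extensions \cite{FHLM}. Our potential function is a variant of the variational Gaussian objective \cite{OA}, and the reweighting in Lemma~\ref{lem:gauss}(iii) is a form of the level-one inequality \cite{Tal}. The lower bound follows the hidden set strategy of \cite{FMV,SF}, with a new family of functions.

Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:conv} analyzes it. Section~\ref{sec:lower} proves the lower bound and can be read independently. Section~\ref{sec:final} discusses what remains open.

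\section{The Algorithm}\label{sec:alg}
Let $V=\{1,\dots,n\}$ with $n\ge2$. The problem is
\[
\phi^*=\min_{S\subseteq V}\phi(S),
\]
where $\phi$ is submodular, that is, $\phi(S\cup S')+\phi(S\cap S')\le\phi(S)+\phi(S')$ for all $S,S'$. We can evaluate only a set function $f$, and we know numbers $\epsilon>0$ and $M\ge2\epsilon$ such that
\begin{equation}\label{eq:model}
|f(S)-\phi(S)|\le\epsilon,\qquad|\phi(S)|\le M,\qquad\text{for all } S\subseteq V.
\end{equation}

We first recall the Lov\'asz extension. Let $\psi$ be any set function on a ground set $A$, and let $\pi$ be an ordering of $A$. The \emph{marginal vector} $y_\pi$ has, in position $\pi(k)$, the entry
\[
\psi(\{\pi(1),\dots,\pi(k)\})-\psi(\{\pi(1),\dots,\pi(k-1)\}).
\]
For $x\in\R^A$, define $\wh\psi(x)=x^Ty_\pi$, where $\pi$ sorts $x$ in decreasing order. This function is continuous, piecewise linear and positively homogeneous, and it depends linearly on $\psi$. It satisfies $\wh\psi(x+t\one)=\wh\psi(x)+t(\psi(A)-\psi(\emptyset))$. Summation by parts gives
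\begin{align}
\wh\psi(x)+\psi(\emptyset)&=\int_0^1\psi(\{i:x_i>t\})\,dt&&\text{if }x\in[0,1]^A,\label{eq:level}\\
|\wh\psi(x)|&\le3\|x\|_\infty&&\text{if }\psi(\emptyset)=0\text{ and }|\psi|\le1.\label{eq:small}
\end{align}
If $\psi$ is submodular, the theorem of Edmonds \cite{Edmonds,Lovasz} states that
\begin{equation}\label{eq:edmonds}
\wh\psi(x)=\max_\pi\;x^Ty_\pi\qquad\text{for all }x\in\R^A.
\end{equation}

Our problem is thus equivalent to minimizing the convex function $\wh\phi$ over $[0,1]^n$. The marginal vectors of $f$ approximate its subgradients with an error of up to $2\epsilon$ in each entry, which is the source of the bound $O(n\epsilon)$.

To do better at a point $p$, we split the elements into $J$ blocks according to the value of $p_i$. We keep the blocks in order and perturb $p$ only within each block. On a block of $d$ elements, long differences will incur an error of about $\sqrt d\,\epsilon$ and a bias of about $d\epsilon/J$. The total is about $(\sqrt{nJ}+n/J)\epsilon$, which is smallest for $J\approx n^{1/3}$.

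Let $\mu=M/\epsilon$. \emph{In this section and the next we rescale the functions so that $\epsilon=1/2$.} With natural logarithms, the parameters are
\begin{equation}\label{eq:par}
\begin{gathered}
\Lambda=10^5\,n\log(n\mu),\qquad \ell=\log\Lambda,\qquad s=100\ell,\\
B=\Lambda^3,\qquad \eta=1/(7B),\qquad J=\lceil6(n\ell)^{1/3}\rceil .
\end{gathered}
\end{equation}

Algorithm~\ref{alg:block} treats one block. The differencing intervals are described by a covariance matrix $\Sigma$, and $\zeta$ denotes a standard Gaussian vector in $\R^d$. The curvature that we want to see across these intervals is
\[
T(\Sigma)=sI-B\,\Sigma(\Sigma-I)_+,
\]
where $(\cdot)_+$ is the positive part of a symmetric matrix. This target equals $s$ in directions of length at most one. Its second term stops the lengthening soon after that length is reached.

\begin{algorithm}[H]
\caption{Differencing over Lengthened Intervals}\label{alg:block}
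\begin{algorithmic}[1]
\Statex \textbf{Input:} a set function $f$ on $d\le n$ elements with $f(\emptyset)=0$; a point $u\in[0,1]^d$.
\State Let $y_0$ be the marginal vector of $f$ for an ordering that sorts $u$.
\State Define $H(x)=\min\{\wh f(x)-y_0^Tx,\;B\}$ and set $\Sigma\gets(n\mu)^{-2}I$.
\For{$k=1,\dots,\lfloor\Lambda^5\rfloor$}
\State Set $W\gets\Sigma^{1/2}$. Average $\lceil\Lambda^{18}\rceil$ fresh samples to obtain estimates $\wt b,\wt C$ of
\[
b=\E\big[H(u+W\zeta)\,\zeta\big],\qquad C=\E\big[H(u+W\zeta)(\zeta\zeta^T-I)\big].
\]
\State $D\gets T(\Sigma)-\wt C$
\State \textbf{if} $\|D\|_F\le3$ \textbf{then return} $y=y_0+W^{-1}\wt b$\label{line:stop}
\State $\Sigma\gets W\big(I+\eta D/\|D\|_F\big)W$\label{line:len}
\EndFor
\State \textbf{return} $y_0$
\end{algorithmic}
\end{algorithm}

Step~\ref{line:len} lengthens the intervals where the measured curvature is below the target, and shortens them where it is above. The truncation at $B$ keeps the running time polynomial in $\log\mu$. The outer iteration is the ordinary ellipsoid method.

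\begin{algorithm}[H]
\caption{Submodular Minimization with Errors}\label{alg:main}
\begin{algorithmic}[1]
\State Let $E_0$ be the ball circumscribed about $[0,1]^n$, and let $K=\lceil2n(n+1)\log(n\mu)\rceil$.
\For{$k=0,\dots,K-1$}
\State Let $p$ be the center of $E_k$.
\If{$p\notin[0,1]^n$}
\State Let $y$ be the outward normal of a violated bound.
\Else
\State Record the sets $\{i:p_i>t\}$, $0\le t<1$, and their values under $f$.
\State For $j=1,\dots,J$, let $t_j=1-j/J$ and $A_j=\{i:t_j<p_i\le t_j+1/J\}$.
\State Add the elements with $p_i=0$ to $A_J$, and let $P_j=A_1\cup\dots\cup A_{j-1}$.
\State For each nonempty $A_j$, compute the subvector $y_{A_j}$ by Algorithm~\ref{alg:block} with input
\[
f_j(U)=f(P_j\cup U)-f(P_j)\quad(U\subseteq A_j),\qquad u_j=J\,(p_{A_j}-t_j\one).
\]
\State \textbf{if} $y=0$ \textbf{then} leave the loop
\EndIf
\State Let $E_{k+1}$ be the smallest ellipsoid containing $\{z\in E_k:y^T(z-p)\le0\}$.
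\EndFor
\State \textbf{return} a recorded set with the least value of $f$.
\end{algorithmic}
\end{algorithm}

One evaluation of $H$ takes at most $n+1$ evaluations of $f$, and every loop has length polynomial in $\Lambda$. The total work is therefore polynomial in $n$ and $\log(M/\epsilon)$. Here we work in exact real arithmetic, with Gaussian sampling and symmetric eigendecomposition available at polynomial cost.

\section{Convergence Analysis}\label{sec:conv}
We show that the vectors $y$ are approximate subgradients of the true extension $\wh\phi$. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\langle\cdot,\cdot\rangle$ for the Frobenius inner product, and $\|F\|_{L^2}=(\E F^2)^{1/2}$.

\begin{assum}\label{ass}
The function $\phi$ is submodular, \eqref{eq:model} holds, and $f$ is fixed before the algorithm draws its random samples.
\end{assum}

No other structure is imposed on the errors. These assumptions are in force throughout the section. We also need some facts about Gaussian differences, which are proved in the Appendix.

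\begin{lem}\label{lem:gauss}
For a square integrable function $F(\zeta)$, let $b(F)=\E[F\zeta]$ and $C(F)=\E[F(\zeta\zeta^T-I)]$.
\begin{enumerate}
\item[(i)] $\|b(F)\|\le\|F\|_{L^2}$ and $\|C(F)\|_F\le\sqrt2\,\|F\|_{L^2}$.
\item[(ii)] If $X$ is symmetric and $\|X\|_F\le1/2$, then
\[
\big|\E F((I+X)^{1/2}\zeta)-\E F(\zeta)-\tfrac12\langle C(F),X\rangle\big|\le\|F\|_{L^2}\|X\|_F^2 .
\]
\item[(iii)] If $F$ is Lipschitz, then $b(F)=\E\nabla F$ and $\tr C(F)=\E[\zeta^T\nabla F]$. Moreover, for $\|v\|\le1$ and $r>0$ there is a weight $w(\zeta)\in[0,2]$ with $\E w=1$ such that, for all $a\in\R^d$,
\[
\E[w\,a^T\nabla F]\ge a^Tb(F)+\frac1r\Big(v^TC(F)a-5e^{-r^2/8}\|F\|_{L^2}\|a\|\Big).
\]
\item[(iv)] If $0\preceq\Sigma\preceq2I$, then $\E\|\Sigma^{1/2}\zeta\|_\infty^2\le8\log(\sqrt2\,d)$.
\end{enumerate}
\end{lem}

\subsection{Existence of Suitable Intervals}
We begin with a single call of Algorithm~\ref{alg:block}. The true function on block $j$ is $\phi_j(U)=\phi(P_j\cup U)-\phi(P_j)$, which is submodular. Through Theorem~\ref{thm:block} we drop the index $j$, so that
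\[
f(\emptyset)=\phi(\emptyset)=0,\qquad|f-\phi|\le1,\qquad|\phi|\le\mu .
\]
Define
\[
g(x)=\wh\phi(x)-y_0^Tx,\qquad h(x)=\min\{g(x),B\}.
\]
Thus $H$ is the observed version of $h$. The vector $y_0$ is within $2d$, in the $1$-norm, of a marginal vector of $\phi$. Hence \eqref{eq:edmonds} and \eqref{eq:small} give
\begin{equation}\label{eq:point}
g(x)\ge-2d\|x\|_\infty,\qquad|H(x)-h(x)|\le3\|x\|_\infty .
\end{equation}

Inside expectations, $x$ will stand for $u+W\zeta$. We use freely that $d\le10^{-5}\Lambda$ and $1\le\ell\le10^{-4}\Lambda$. If $\|\Sigma\|\le2$, Lemma~\ref{lem:gauss}(iv) shows that $\|x\|_\infty$ has $L^2$ norm at most $1+\sqrt{8\ell}\le4\sqrt\ell$. In that case
\begin{equation}\label{eq:basic}
\begin{gathered}
\|H-h\|_{L^2}\le12\sqrt\ell,\qquad \E\max\{-g,0\}\le8d\sqrt\ell,\\
\E H\ge-20d\sqrt\ell,\qquad\max\{\|H\|_{L^2},\|h\|_{L^2}\}\le2B .
\end{gathered}
\end{equation}

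The first lemma shows that the target curvature is reached.

\begin{lem}\label{lem:stop}
With probability at least $1-\Lambda^{-4}$, Algorithm~\ref{alg:block} returns in step~\ref{line:stop}, and at that moment
\[
\|\Sigma\|\le\tfrac32,\qquad\E H\le\ell\Lambda,\qquad\|\wt b-b\|\le1,\qquad\|C-T(\Sigma)\|_F\le4 .
\]
\end{lem}

\begin{proof}
Consider the potential
\[
\Psi(\Sigma)=2\,\E H(u+\Sigma^{1/2}\zeta)-s\log\det\Sigma+\tfrac B2\|(\Sigma-I)_+\|_F^2 .
\]
If $\|\Sigma\|\le2$, each of the first two terms is at least $-\ell\Lambda/2$, by \eqref{eq:basic} and \eqref{eq:par}. The marginal vectors of $f$ have entries of size at most $4\mu$, and $\wh f(u)=y_0^Tu$. Hence $H(x)\le8d\mu\|x-u\|_\infty$, and initially
\[
\Psi\le16\sqrt{8\ell}+2sd\log(n\mu)\le\ell\Lambda .
\]

Call an iteration \emph{accurate} if $\|\wt b-b\|\le1$ and $\|\wt C-C\|_F\le1$. We claim that accurate iterations preserve the bounds $\|\Sigma\|\le3/2$ and $\Psi\le\ell\Lambda$. Suppose that step~\ref{line:len} is executed. Write $X=\eta D/\|D\|_F$ and $\Sigma'=W(I+X)W$. The three terms of $\Psi$ increase by at most
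\[
\langle C,X\rangle+4B\eta^2,\qquad-s\tr X+s\eta^2,\qquad B\langle\Sigma(\Sigma-I)_+,X\rangle+2B\eta^2,
\]
respectively. The first bound is Lemma~\ref{lem:gauss}(ii). The second follows from $\log(1+t)\ge t-t^2$ for $|t|\le1/2$. The third holds because $\frac12\|(\Sigma-I)_+\|_F^2$ is half the squared distance to a convex set, and so has the $1$-Lipschitz gradient $(\Sigma-I)_+$. Since $\|D\|_F>3$,
\[
\Psi(\Sigma')-\Psi(\Sigma)\le\langle C-T(\Sigma),X\rangle+7B\eta^2\le-2\eta+\eta=-\eta .
\]
Also $\|\Sigma'\|\le\frac32(1+\eta)\le2$. The lower bounds on the first two terms of $\Psi$ then give $\frac B2\|(\Sigma'-I)_+\|_F^2\le2\ell\Lambda$. Therefore $\|\Sigma'\|\le3/2$, which proves the claim.

If all iterations are accurate, $\Psi$ stays in $[-\ell\Lambda,\ell\Lambda]$. There are then at most $2\ell\Lambda/\eta=14\ell\Lambda^4$ updates, so the algorithm returns in step~\ref{line:stop}. The four stated bounds follow from the claim and the stopping test.

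It remains to bound the probability of a first inaccurate iteration. When $\|\Sigma\|\le2$, \eqref{eq:point} gives $|H|\le2B(1+\|\zeta\|)$. Thus
\[
\E\big[H^2\big(\|\zeta\|^2+\|\zeta\zeta^T-I\|_F^2\big)\big]\le8B^2\,\E\big[(1+\|\zeta\|^2)(\|\zeta\|^4+d)\big]\le160B^2d^3\le\Lambda^9 .
\]
By Chebyshev's inequality, such an iteration is inaccurate with conditional probability at most $\Lambda^{-9}$. There are at most $\Lambda^5$ iterations.
\end{proof}

We call a run \emph{successful} if the conclusion of Lemma~\ref{lem:stop} holds.

\subsection{The Effect of Lengthening}
Fix a successful run and its final matrix $\Sigma=W^2$. Let $F(\zeta)=h(u+W\zeta)$, and let $b_h=b(F)$ and $C_h=C(F)$ be the differences of the true function. Lemma~\ref{lem:gauss}(i), \eqref{eq:basic} and Lemma~\ref{lem:stop} give
\begin{equation}\label{eq:err}
\|\wt b-b_h\|\le13\sqrt\ell,\qquad\|C_h-T(\Sigma)\|_F\le21\sqrt\ell .
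\end{equation}

The error in the slope $y^Tz$ can therefore be as large as $13\sqrt\ell\,\|W^{-1}z\|$, which is enormous if the intervals along $z$ are short. But an interval stays short only if the function is strongly curved across it. The slopes along $z$ then vary widely, so their average lies well below their upper bound $g(z)$. The next lemma shows that this slack absorbs the error.

\begin{lem}\label{lem:absorb}
(Curvature Absorbs the Error) In a successful run, for every $z\in[-1,1]^d$, the vector $a=W^{-1}z$ satisfies
\[
a^Tb_h+13\sqrt\ell\,\|a\|\le g(z)+18\sqrt{d\ell}.
\]
\end{lem}

\begin{proof}
We first check that truncation is rare. By Lemma~\ref{lem:stop} and \eqref{eq:basic},
\[
\E\max\{h,0\}\le\ell\Lambda+12\sqrt\ell+8d\sqrt\ell\le2\ell\Lambda .
\]
Hence $\Pr[g(x)\ge B]\le2\ell/\Lambda^2\le1/(4d)$.

Almost surely $a^T\nabla F=z^T\nabla h(x)$, and $g(x)\ne B$ by homogeneity. Where $g(x)<B$, this slope is at most $g(z)$, by \eqref{eq:edmonds}. Where $g(x)>B$, it is zero, which is at most $g(z)+2d$ by \eqref{eq:point}. Every weight $w\in[0,2]$ with mean one therefore satisfies
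\[
\E[w\,a^T\nabla F]\le g(z)+4d\Pr[g(x)\ge B]\le g(z)+1 .
\]
We apply Lemma~\ref{lem:gauss}(iii) with $r=6\sqrt\ell$. Since $5e^{-r^2/8}\|F\|_{L^2}\le10\Lambda^{-3/2}\le1$, we obtain
\begin{equation}\label{eq:tilt}
a^Tb_h+\frac{v^TC_ha-\|a\|}{6\sqrt\ell}\le g(z)+1\qquad\text{whenever }\|v\|\le1 .
\end{equation}

Write $a=a_1+a_2$, where $a_1$ is the projection of $a$ onto the eigenspaces of $\Sigma$ with eigenvalues at most one. Then $\|a_2\|\le\|z\|\le\sqrt d$ and $T(\Sigma)a_1=sa_1$. Choose $v=a_1/\|a_1\|$, or $v=0$ if $a_1=0$. By \eqref{eq:err},
\[
v^TC_ha-\|a\|\ge s\|a_1\|-(21\sqrt\ell+1)\|a\|\ge78\ell\,\|a\|-100\ell\sqrt d .
\]
Substitution in \eqref{eq:tilt} proves the lemma, because $1+\frac{100}6\sqrt{d\ell}\le18\sqrt{d\ell}$.
\end{proof}

\subsection{Properties of the Cuts}
An exact subgradient at $u$ defines a linear function that lies below $\wh\phi$ and touches it at $u$. The output of Algorithm~\ref{alg:block} has the first property with an error of about $\sqrt d$, and the second with an error of about $d$.

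\begin{thm}\label{thm:block}
In a successful run, the output $y$ of Algorithm~\ref{alg:block} satisfies
\begin{align}
y^Tz&\le\wh\phi(z)+18\sqrt{d\ell}\qquad\text{for all }z\in[-1,1]^d,\label{eq:below}\\
y^Tu&\ge\wh\phi(u)-300\,d\ell .\label{eq:touch}
\end{align}
\end{thm}

\begin{proof}
With $a=W^{-1}z$ we have $y^Tz=y_0^Tz+a^T\wt b$. Thus \eqref{eq:below} follows from \eqref{eq:err} and Lemma~\ref{lem:absorb}.

Now let $a=W^{-1}u$. Then $(a+\zeta)^T\nabla F=x^T\nabla h(x)$. Since $g$ is positively homogeneous, Lemma~\ref{lem:gauss}(iii) and \eqref{eq:basic} give
\[
a^Tb_h+\tr C_h=\E[x^T\nabla h(x)]=\E\big[g(x)\,1_{\{g(x)<B\}}\big]\ge-8d\sqrt\ell .
\]
From $T(\Sigma)\preceq sI$ and \eqref{eq:err} we get $\tr C_h\le sd+21\sqrt{d\ell}\le121d\ell$. Hence $a^Tb_h\ge-129d\ell$. Using \eqref{eq:err}, and then Lemma~\ref{lem:absorb} with $z=u$,
\[
a^T\wt b\ge a^Tb_h-13\sqrt\ell\,\|a\|\ge2a^Tb_h-g(u)-18\sqrt{d\ell}\ge-g(u)-276\,d\ell .
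\]
Finally, $y_0^Tu=\wh\phi(u)-g(u)$, and $g(u)=\wh\phi(u)-\wh f(u)\le3$. Therefore $y^Tu\ge\wh\phi(u)-6-276d\ell$, which implies \eqref{eq:touch}.
\end{proof}

We now return to the full ground set and restore the index $j$. This is where submodularity gives more than convexity: the blocks can be treated independently, and the larger error \eqref{eq:touch} is multiplied by the width $1/J$ of a block.

\begin{cor}\label{cor:cut}
Let $p\in[0,1]^n$ be a center in Algorithm~\ref{alg:main}, and suppose that all runs of Algorithm~\ref{alg:block} at $p$ are successful. Then
\[
\wh\phi(z)\ge\wh\phi(p)+y^T(z-p)-146\,(n\ell)^{2/3}\qquad\text{for all }z\in[0,1]^n .
\]
\end{cor}

\begin{proof}
Concatenating marginal vectors of $\phi_1,\dots,\phi_J$ yields a marginal vector of $\phi$. Hence \eqref{eq:edmonds} gives $\sum_j\wh\phi_j(z_{A_j})\le\wh\phi(z)$. Equality holds at $z=p$, because the blocks are listed in decreasing order of $p$.

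Let $d_j=|A_j|$, so that $\sum_j\sqrt{d_j}\le\sqrt{nJ}$. Summing \eqref{eq:below} over the blocks gives
\[
y^Tz\le\wh\phi(z)+18\sqrt{nJ\ell}.
\]
Next, \eqref{eq:below} at the point $-\one$ gives $y_{A_j}^T\one\ge\phi_j(A_j)-18\sqrt{d_j\ell}$. We have $p_{A_j}=t_j\one+u_j/J$ with $t_j\in[0,1]$, and $\wh\phi_j(p_{A_j})=t_j\phi_j(A_j)+\wh\phi_j(u_j)/J$. With \eqref{eq:touch}, summation over the blocks yields
\[
y^Tp\ge\wh\phi(p)-18\sqrt{nJ\ell}-300\,n\ell/J .
\]
Since $6(n\ell)^{1/3}\le J\le7(n\ell)^{1/3}$, the errors add up to at most $(36\sqrt7+50)(n\ell)^{2/3}\le146(n\ell)^{2/3}$.
\end{proof}

\subsection{Convergence Result}
The ellipsoid method does not accumulate errors of this kind, and so we arrive at the upper bound.

\begin{thm}\label{thm:upper}
Suppose that Assumptions~\ref{ass} hold. Algorithm~\ref{alg:main} runs in time polynomial in $n$ and $\log(M/\epsilon)$. With probability at least $1-1/\Lambda$, its output $S$ satisfies
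\[
\phi(S)\le\phi^*+300\,\epsilon\,(n\ell)^{2/3},
\]
where $\Lambda=10^5n\log(nM/\epsilon)$ and $\ell=\log\Lambda$.
\end{thm}

\begin{proof}
The running time was bounded in Section~\ref{sec:alg}. There are at most $nK\le\Lambda^3$ runs of Algorithm~\ref{alg:block}. By Lemma~\ref{lem:stop}, all are successful with probability at least $1-1/\Lambda$. Assume that this is the case.

Let $z^*$ be the indicator vector of a minimizer of $\phi$, and let
\[
Z=(1-\mu^{-1})z^*+\mu^{-1}[0,1]^n .
\]
With $\epsilon=1/2$, the values of $\wh\phi$ on the cube differ by at most $\mu$. By convexity, $\wh\phi\le\wh\phi(z^*)+1$ on $Z$.

We claim that some center $p\in[0,1]^n$ and some $z\in Z$ satisfy $y^T(z-p)\ge0$. This is clear if the loop ends with $y=0$. Otherwise, each of the $K$ central cuts multiplies the volume by at most $e^{-1/(2n+2)}$ \cite{GLS}. Since $E_0$ has volume at most $n^{n/2}$, the volume of $E_K$ is less than $\mu^{-n}$, which is the volume of $Z$. Some cut must therefore remove a point of $Z$. The cuts made at centers outside the cube remove none, and the claim follows.

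For this center, Corollary~\ref{cor:cut} gives $\wh\phi(p)\le\wh\phi(z^*)+1+146(n\ell)^{2/3}$. By \eqref{eq:level}, one of the sets recorded at $p$ has true value at most $\phi^*+1+146(n\ell)^{2/3}$. Selecting the output by $f$ loses at most $2\epsilon=1$ more. The gap is thus at most $150(n\ell)^{2/3}=300\,\epsilon\,(n\ell)^{2/3}$.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}
We now show that the exponent $2/3$ cannot be improved. For $S\subseteq V$ and a real threshold $t$, define
\[
c_i(S,t)=\begin{cases}(i-t)_+&\text{if }i\in S,\\(t-i)_+&\text{if }i\notin S,\end{cases}
\qquad\qquad
\phi_0(S)=\min_{t\in[0,n]}\sum_{i=1}^nc_i(S,t).
\]
The function $\phi_0\ge0$ measures how far $S$ is from an initial segment of $V$. The minimum is attained at an integer $t$, since all breakpoints are integers.

The hard instances give a hidden set $R$ its own threshold, and pay a reward for separating the two thresholds. Fix $\lambda\in[1,n]$ and put $\gamma=n^{1/3}\lambda^{2/3}$, so that $\lambda\le\gamma\le n$. Define
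\begin{equation}\label{eq:hard}
\phi_R(S)=\min_{\substack{0\le\alpha\le\beta\le n\\ \alpha,\beta\in\mathbb Z}}\Big\{\sum_{i\in R}c_i(S,\beta)+\sum_{i\notin R}c_i(S,\alpha)-\gamma(\beta-\alpha)\Big\}.
\end{equation}

\begin{lem}\label{lem:sub}
The functions $\phi_0$ and $\phi_R$ are submodular. They satisfy $-n^2\le\phi_R\le\phi_0\le n^2$, and $\phi_R(R)=-\gamma n$.
\end{lem}

\begin{proof}
We have $c_i(S,t)=(t-i)_++i\,1_{\{i\in S\}}-t\,1_{\{i\in S\}}$. The first two terms depend on one scalar variable each, and the last is submodular in the pair $(1_{\{i\in S\}},t)$. The expression in braces in \eqref{eq:hard} is therefore submodular on the lattice of triples $(S,\alpha,\beta)$ with $\alpha\le\beta$.

Given optimal thresholds for $S$ and $S'$, use their componentwise maximum for $S\cup S'$ and their componentwise minimum for $S\cap S'$. This shows that $\phi_R$ is submodular. The same argument applies to $\phi_0$.

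The choice $\alpha=\beta$ gives $\phi_R\le\phi_0\le n^2$. Since the costs are nonnegative, $\phi_R\ge-\gamma n\ge-n^2$. The value $-\gamma n$ is attained at $S=R$, $\alpha=0$, $\beta=n$.
\end{proof}

We choose $R$ at random, leaving out each element $i$ independently with probability
\[
q_i=\frac{n+i}{3n}\in\big[\tfrac13,\tfrac23\big].
\]
The slope of $q_i$ is essential. A set that is far from every initial segment has large chance correlations with $R$. The slope makes the expected cost of separating the thresholds grow faster than those correlations.

\begin{lem}\label{lem:hide}
For every fixed $S\subseteq V$,
\[
\Pr\big[\phi_R(S)<\phi_0(S)-150\gamma^2\big]\le n^2e^{-\lambda}.
\]
\end{lem}

\begin{proof}
The pairs with $\alpha=\beta$ in \eqref{eq:hard} have value at least $\phi_0(S)$. Fix one of the at most $n^2$ other pairs, and let $\delta=\beta-\alpha\ge1$. Let $\tau_i=\beta$ if $i\in R$ and $\tau_i=\alpha$ otherwise, and put $Y=\sum_ic_i(S,\tau_i)$. It suffices to show that $Y-\gamma\delta\ge\phi_0(S)-150\gamma^2$ with probability at least $1-e^{-\lambda}$.

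\emph{The mean.} The map $t\mapsto\beta-\delta(n+t)/(3n)$ sends $[\alpha,\beta]$ into its interior, so it has a fixed point $t\in(\alpha,\beta)$. Let
\[
G=\sum_ic_i(S,t)\ge\phi_0(S).
\]
Since $\E\tau_i=\beta-\delta q_i$, we have $i-\E\tau_i=(1+\frac{\delta}{3n})(i-t)$. Consequently $\sum_ic_i(S,\E\tau_i)=(1+\frac\delta{3n})G$. Whether or not $i\in S$,
\[
\E c_i(S,\tau_i)-c_i(S,\E\tau_i)=\min\big\{\E(i-\tau_i)_+,\ \E(\tau_i-i)_+\big\}.
\]
This is nonnegative, and for $\alpha<i<\beta$ it is at least $\frac13\min\{i-\alpha,\beta-i\}$. The latter minima sum to $\lfloor\delta^2/4\rfloor\ge\delta(\delta-1)/4$. Hence
\begin{equation}\label{eq:mean}
\E Y\ge G+\delta\Big(\frac G{3n}+\frac{\delta-1}{12}\Big).
\end{equation}

\emph{The fluctuations.} Let $m$ be the number of elements with $c_i(S,t)>0$. Each of them contributes $|i-t|$ to $G$, and the $k$th nearest integer to $t$ is at distance at least $(k-1)/2$. Thus $G\ge m(m-1)/4$, and so $m\le1+2\sqrt G$.

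If $c_i(S,\alpha)\ne c_i(S,\beta)$, then either $\alpha<i<\beta$ or $c_i(S,t)>0$. At most $\delta+2\sqrt G$ terms of $Y$ are therefore random. They are independent, and each has range at most $\delta$. By Hoeffding's inequality, with probability at least $1-e^{-\lambda}$,
\begin{equation}\label{eq:dev}
Y\ge\E Y-\delta\sqrt{\lambda(\delta+2\sqrt G)/2}\ge\E Y-\delta\Big(\sqrt{\lambda\delta/2}+\sqrt\lambda\,G^{1/4}\Big).
\end{equation}

\emph{The comparison.} Since $\gamma^3=n\lambda^2$, the inequality of arithmetic and geometric means gives
\[
\sqrt\lambda\,G^{1/4}=\Big(\frac Gn\Big)^{1/4}\gamma^{3/4}\le\frac G{4n}+\frac{3\gamma}4,\qquad\sqrt{\lambda\delta/2}\le\frac\delta{24}+3\lambda .
\]
Combining these bounds with \eqref{eq:mean}, \eqref{eq:dev} and $1\le\lambda\le\gamma$, we obtain
\[
Y-\gamma\delta\ge G+\delta\Big(\frac\delta{24}-5\gamma\Big)\ge\phi_0(S)-150\gamma^2 .\qedhere
\]
\end{proof}

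An error of order $\gamma^2$ thus conceals a minimum of depth $\gamma n$.

\begin{thm}\label{thm:lower}
Let $\epsilon>0$ and $M=n^2\epsilon$. Consider any randomized algorithm that makes at most $N$ evaluations, and let $\lambda=\log(4n^2(N+1))$. There is a pair $(\phi,f)$ satisfying Assumptions~\ref{ass} on which, with probability at least $3/4$, the output $S$ satisfies
\[
\phi(S)-\phi^*\ge\epsilon\Big(\frac1{150}\Big(\frac n\lambda\Big)^{2/3}-1\Big).
\]
\end{thm}

\begin{proof}
The bound is trivial if $\lambda>n$, so let $\lambda\le n$. By scaling we may take $\epsilon=150\gamma^2$. Define $f_R=\min\{\phi_0,\phi_R+\epsilon\}$. By Lemma~\ref{lem:sub}, each pair $(\phi_R,f_R)$ satisfies \eqref{eq:model}, as does $(\phi_0,\phi_0)$.

Fix the random choices of the algorithm and run it with the oracle $\phi_0$. Its queries and its output form a list of at most $N+1$ sets that does not depend on $R$. By Lemma~\ref{lem:hide}, with probability at least $3/4$ we have $\phi_R\ge\phi_0-\epsilon$, and hence $f_R=\phi_0$, on the whole list. In that event the run with the oracle $f_R$ is identical, and its output has $\phi_R(S)\ge-\epsilon$. The optimality gap is then at least
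\[
\gamma n-\epsilon=\epsilon\Big(\frac n{150\gamma}-1\Big)=\epsilon\Big(\frac1{150}\Big(\frac n\lambda\Big)^{2/3}-1\Big).
\]
By averaging, there is a fixed $R$ for which this event has probability at least $3/4$ over the random choices of the algorithm.
\end{proof}

\section{Final Remarks}\label{sec:final}
When $M/\epsilon$ is a polynomial in $n$ of size at least $n^2$, Theorems~\ref{thm:upper} and~\ref{thm:lower} place the best accuracy attainable in polynomial time between constant multiples of $\epsilon(n/\log n)^{2/3}$ and $\epsilon(n\log n)^{2/3}$. Submodular functions are thus more sensitive to errors than modular functions, and less sensitive than general convex functions. For fixed $c\in(0,2/3)$, Theorem~\ref{thm:lower} also shows that accuracy $n^{2/3-c}\epsilon$ requires $\exp(\Omega(n^{3c/2}))$ evaluations.

The algorithm departs from the classical ellipsoid method only in how it takes differences. Corollary~\ref{cor:cut} uses nothing about the origin of the point $p$, so the same approximate subgradients can be supplied to other methods based on the Lov\'asz extension.

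Some questions remain. The two bounds differ by a factor of order $(\log n)^{4/3}$. Our parameters were chosen to keep the proofs short, and the resulting polynomial is far too large for practical use. We also do not know whether a deterministic method can attain the exponent $2/3$.

\section{Appendix A}
\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
(i) For a vector $v$ and a symmetric matrix $X$, we have $\E(v^T\zeta)^2=\|v\|^2$ and $\E\langle X,\zeta\zeta^T-I\rangle^2=2\|X\|_F^2$. Both bounds follow from the Cauchy--Schwarz inequality.

(ii) Let $\rho$ be the density of $N(0,I+X)$ relative to $N(0,I)$. Put $q=\frac12\langle X,\zeta\zeta^T-I\rangle$ and $t=\|X\|_F^2\le1/4$. Then $\E\rho=1$, $\E q=0$ and $\E[\rho q]=\E q^2=t/2$. Diagonalizing $X$ gives $\E\rho^2=\det(I-X^2)^{-1/2}\le(1-t)^{-1/2}$. Hence
\[
\E(\rho-1-q)^2\le(1-t)^{-1/2}-1-t/2\le t^2 .
\]
The quantity to be bounded is $|\E[F(\rho-1-q)]|$, so the Cauchy--Schwarz inequality applies again.

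(iii) The two identities follow from Gaussian integration by parts. For a piecewise linear $\theta:\R\to\R$, the same rule gives
\begin{equation}\label{eq:ibp}
\E\big[\theta(v^T\zeta)\,a^T\nabla F\big]=\E\Big[F\,\big(\theta(v^T\zeta)\,a^T\zeta-\theta'(v^T\zeta)\,a^Tv\big)\Big].
\end{equation}
For $\theta(t)=t$, the right side is $v^TC(F)a$.

Let $\chi(t)$ be the projection of $t$ onto $[-r,r]$, and set $w=1+\chi(v^T\zeta)/r$. Then $w\in[0,2]$ and $\E w=1$. For $\theta(t)=t-\chi(t)$, the integrand on the right of \eqref{eq:ibp} is bounded in absolute value by
\[
|F|\,\big(|v^T\zeta|\,|a^T\zeta|+\|a\|\big)\,1_{\{|v^T\zeta|>r\}} .
\]
We apply H\"older's inequality with exponents $2,4,4$, using $\E\zeta_1^8=105$ and $\Pr[|v^T\zeta|>r]\le e^{-r^2/2}$. The expectation of the last display is then at most
\[
(105^{1/4}+1)\,e^{-r^2/8}\|F\|_{L^2}\|a\|\le5e^{-r^2/8}\|F\|_{L^2}\|a\| .
\]
Subtracting the two instances of \eqref{eq:ibp} and dividing by $r$ gives the stated inequality.

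(iv) Each coordinate $\xi_i$ of $\Sigma^{1/2}\zeta$ has variance at most $2$, so $\E e^{\xi_i^2/8}\le\sqrt2$. By Jensen's inequality, $\exp(\E\max_i\xi_i^2/8)\le\sqrt2\,d$.
\end{proof}

\end{document}
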